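# The Capacity of the Multi-Antenna Cognitive Radio Channel Is Not Computable

Claude

*Autonomous unpublished manuscript*

## Abstract

A cognitive radio that knows the message of a licensed (primary) user can share that user's band. For single antennas and a low interference gain, Jovičić and Viswanath found the largest rate at which it can do so without lowering the primary rate. We consider the same Gaussian channel with multiple antennas, constant rational gains and average power constraints. We prove that no algorithm computes its capacity region, or the largest cognitive rate that leaves the primary rate intact, even to within any fixed number of bits. It is undecidable whether the two users can attain their single-user capacities simultaneously. Undecidability holds even when the cognitive link sees no interference and the low-interference-gain condition fails in only one direction of the input space.

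## 1 Introduction

The case for cognitive radio rests on the idea that a secondary device can reuse licensed spectrum at no cost to its owner. In the model of Devroye, Mitran and Tarokh [2], the cognitive transmitter knows the primary message in advance. It can therefore precode against the primary signal and also relay it. The resulting network is the interference channel with degraded message sets (IC-DMS). We study the following question:

*Given the gains and powers of a Gaussian cognitive channel, how fast can the cognitive radio communicate while the primary user keeps the rate it would have alone?*

Jovičić and Viswanath [1] answered this for single antennas when the cognitive signal is weaker at the primary receiver than at its own. They did so by finding the whole capacity region of the IC-DMS, as did Wu, Vishwanath and Arapostathis [3]. Capacity is also known under very strong interference [4] and in further regimes [5], and it is known to within one bit for all scalar gains [5]. With multiple antennas, Sridharan and Vishwanath [6] showed that the scheme of [1] remains optimal for a class of channels. Rini and Goldsmith [7] approximated the region to within a gap that depends on the number of antennas. If the primary transmitter also knew the cognitive message, we would have a Gaussian vector broadcast channel, whose capacity region is a finite-dimensional optimization over covariance matrices [8]. It is natural to hope for a similar formula here.

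Our main result is that no formula that can be evaluated exists. From any Turing machine we construct a Gaussian cognitive channel on which both users can attain their single-user capacities if and only if the machine halts.

To prove this, we show that on the constructed channel every good code must, in effect, choose two subspaces of the signal space of a long block. One carries the part of the primary signal that the secondary receiver does not decode. The other carries the part of the cognitive signal that the primary receiver does not decode. The two must be orthogonal at the primary receiver. We then show that choosing them optimally is as hard as finding the entangled value of a nonlocal game, which is uncomputable by the theorem MIP\* = RE [12]. The channel and the codes are classical. Signaling on subspaces of extended blocks is familiar from interference alignment [21]. The new step is a converse that extracts the subspaces from an arbitrary code, with errors that do not depend on its length.

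Uncomputability results are known for channels with memory [16], for solvability of network coding problems [17] and for an entanglement-assisted zero-error capacity [18]. Two-letter coding was recently shown to beat Marton's bound on a broadcast channel [19]. None of these results applies to the channel studied here.

Section 2 defines the channel, and Section 3 states the main result. Section 4 gives the proof, with two longer steps deferred to the appendices. Section 5 discusses what the result means for system design and what it leaves open.

## 2 The Channel Model and Problem Statement

### 2.1 The vector cognitive channel

The primary and cognitive transmitters send real vectors $X_p$ and $X_c$. The primary and secondary receivers observe

$$Y_p=H_{pp}X_p+H_{pc}X_c+Z_p,\qquad Y_s=H_{sp}X_p+H_{sc}X_c+Z_s .$$

The noises are standard Gaussian and independent across time. The matrices are constant and known to all terminals. A channel is specified by these matrices and two powers $P_p,P_c$, all rational. Logarithms are natural.

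### 2.2 Transformation to standard form

Write $T=(X_p,X_c)$, $H_p=[H_{pp}\ H_{pc}]$ and $H_s=[H_{sp}\ H_{sc}]$. An observation $HT+Z$ has the sufficient statistic

$$V_\Omega=\Omega T+\Xi,\qquad \Xi\sim\mathcal N(0,\Omega),\qquad \Omega=H^{\mathsf T}H .$$

The channel is therefore determined by the *SNR matrices* $\Omega_p=H_p^{\mathsf T}H_p$ and $\Omega_s=H_s^{\mathsf T}H_s$. Conversely, any rational $\Omega\succ0$ can be written as $H^{\mathsf T}H$ with $H$ rational: take its $LDL^{\mathsf T}$ factorization and write each pivot as a sum of four rational squares.

A matrix $A$ acting on one channel use acts on a block of $\ell$ uses as $A\otimes I_\ell$, and we keep the symbol $A$. We write $\tau$ for the trace divided by the dimension, $\|A\|_2=\tau(A^{\mathsf T}A)^{1/2}$, and $\|A\|$ for the operator norm.

### 2.3 Coding on the cognitive channel

**Definition 2.1 (Capacity region).** The messages $m_p$ and $m_c$ are independent and uniform. A code of length $n$ sends $X_p^n(m_p)$ and $X_c^n(m_p,m_c)$, with energies at most $nP_p$ and $nP_c$. The primary receiver decodes $m_p$ and the secondary receiver decodes $m_c$. The capacity region $\mathcal C$ is the closure of the set of rate pairs $(R_p,R_c)$ attainable with vanishing average error probability.

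Let $C_p$ and $C_c$ be the capacities of the two links when the other transmitter is silent. Both are given by water-filling.

**Definition 2.2 (Coexistence capacity).** $C_{\rm coex}=\max\{R_c:(C_p,R_c)\in\mathcal C\}$.

Revealing $m_p$ to the secondary receiver shows that $C_{\rm coex}\le C_c$. We allow the two codes to be designed jointly. In [1] the primary receiver is also required to use a single-user decoder, and this restriction is shown to cost nothing in the regime treated there.

## 3 The Main Result

**Theorem 3.1.** *There is an algorithm that maps a Turing machine $\mathsf M$ to a vector cognitive channel and a rational $\kappa>0$ such that:*

1. *if $\mathsf M$ halts, then $(C_p,C_c)\in\mathcal C$;*
2. *if $\mathsf M$ does not halt, then $(C_p-\kappa,\,C_c-\kappa)\notin\mathcal C$.*

*In these channels $Y_s=(X_p+Z',\,X_c+Z'')$, and $H_{sc}^{\mathsf T}H_{sc}-H_{pc}^{\mathsf T}H_{pc}$ has exactly one negative eigenvalue.*

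**Corollary 3.2.** *Fix any $\Gamma>0$. No algorithm approximates $C_{\rm coex}$ to within $\Gamma$ for all vector cognitive channels, and none approximates $\mathcal C$ to within Hausdorff distance $\Gamma$. No algorithm enumerates, for every channel, rational half-planes whose intersection is $\mathcal C$.*

*Proof.* Take $k$ parallel copies of the channel in Theorem 3.1, with powers $kP_p$ and $kP_c$. One use of the new channel is $k$ uses of the old one, so $\mathcal C$, $C_p$, $C_c$ and the gap $\kappa$ are all multiplied by $k$. If $k\kappa>4\Gamma$, either approximation decides whether $\mathsf M$ halts. An enumeration of half-planes would eventually exclude $(C_p,C_c)$ exactly when $\mathsf M$ does not halt, which would make non-halting semidecidable. ∎

The eigenvalue condition in Theorem 3.1 cannot be improved. With no negative eigenvalue, the solution of [1] carries over. To state this, let $\mathcal G$ be the convex hull of the nonnegative rate pairs satisfying

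$$R_c\le\tfrac12\log\det(I+H_{sc}KH_{sc}^{\mathsf T}),\qquad R_p\le\tfrac12\log\frac{\det(I+H_pQH_p^{\mathsf T})}{\det(I+H_{pc}KH_{pc}^{\mathsf T})}.$$

Here $Q$ is a covariance matrix of $T$ that meets the power constraints, and $0\preceq 0\oplus K\preceq Q$.

**Proposition 3.3.** *For every channel and every $\mu\ge1$, the maxima of $\mu R_p+R_c$ over $\mathcal C$ and over $\mathcal G$ agree. If $H_{pc}^{\mathsf T}H_{pc}\preceq H_{sc}^{\mathsf T}H_{sc}$, then $\mathcal C=\mathcal G$.*

This is a routine consequence of known extremal inequalities, in the spirit of [6]. We prove it in Appendix C for comparison only.

## 4 Proof of the Main Result

### 4.1 Construction of the channel

The source of undecidability is the following problem about pairs of subspaces. All projections are orthogonal.

**Proposition 4.1.** *There is an algorithm that maps $\mathsf M$ to an integer $d$, rational symmetric $d\times d$ matrices $B_1\succeq I$, $B_2\succeq I$ and $D$, and rationals $\rho_1<\tau(B_1)$, $\rho_2<\tau(B_2)$, $\Delta>0$, $c_0>0$, such that:*

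*(a) If $\mathsf M$ halts, then for some $\ell$ there are projections $\Pi_1,\Pi_2$ on $\mathbb R^d\otimes\mathbb R^\ell$ with*

$$\Pi_1D\Pi_2=0,\qquad \tau(B_i\Pi_i)\ge\rho_i+\Delta\quad(i=1,2).$$

*(b) If $\mathsf M$ does not halt, then for every $\ell$ and all projections $\Pi_1,\Pi_2$ on $\mathbb R^d\otimes\mathbb R^\ell$,*

$$\tau(B_1\Pi_1)+\tau(B_2\Pi_2)\le\rho_1+\rho_2-\Delta+c_0\|\Pi_1D\Pi_2\|_2 .$$

*Proof.* See Appendix B.

Give each transmitter $m=d+1$ antennas, and call the first $d$ of them the *main* antennas. Put

$$\beta_i=\operatorname{tr}B_i-d\rho_i>0,\qquad \bar B_i=B_i\oplus(-\beta_i),\qquad \bar D=D\oplus0,$$

so that $\operatorname{tr}\bar B_i=d\rho_i$. Let $\delta$ be the reciprocal of a large integer, let $\epsilon=\delta^5$, and let $p\ge\epsilon^{-2}$ be rational. The channel is

$$\Omega_s=I_{2m},\qquad \Omega_p=\begin{bmatrix}I+\epsilon\bar B_1&\delta\bar D\\ \delta\bar D&I-\delta\bar B_2\end{bmatrix},\qquad P_p=P_c=mp. \tag{1}$$

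Here $H_{sc}^{\mathsf T}H_{sc}-H_{pc}^{\mathsf T}H_{pc}=\delta\bar B_2$, which has exactly one negative eigenvalue.

Every constant hidden in $O(\cdot)$ below is computable from the output of Proposition 4.1. None depends on $\delta$, $p$, the block length or the code. We need finitely many inequalities that hold for all small $\delta$, so a suitable $\delta$ is computable. In particular, we take $\delta$ so small that $\Omega_p$ and the perturbations of it used below lie between $I/2$ and $2I$.

Let $\lambda=\frac12\log(1+p)$. Lemma D.1 and the expansion of $\log\det$ about the identity give

$$C_c=m\lambda,\qquad C_p=m\lambda+\tfrac12d\epsilon\rho_1+O(\epsilon^2). \tag{2}$$

They also give, for any input of average power at most $p+1$ per coordinate,

$$\tfrac1nI(T^n;Y_p^n)\le 2m\lambda-\tfrac12d\delta\rho_2+O(\delta^2). \tag{3}$$

The white Gaussian input of power $p$ meets (3) to within $O(\delta^2)$.

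### 4.2 The forward part

Suppose $\mathsf M$ halts. Take $\ell,\Pi_1,\Pi_2$ from Proposition 4.1(a) and treat $\ell$ channel uses as one symbol. Let $E_i\subset\mathbb R^{m\ell}$ be the range of $\Pi_i$, placed on the main antennas, and let $k_i=\dim E_i$. We use rate splitting [23], with

$$X_p=S_0+S_1,\qquad X_c=X_0+X_1 .$$

The four components are independent white Gaussians of power $p$ per dimension on $E_1^\perp$, $E_1$, $E_2^\perp$ and $E_2$, respectively. Split the messages as $m_p=(m_{p0},m_{p1})$ and $m_c=(m_{c0},m_{c1})$, and draw independent random codewords

$$S_0(m_{p0}),\qquad S_1(m_{p1}),\qquad X_0(m_{p0},m_{c0}),\qquad X_1(m_{c1}).$$

The cognitive radio uses its side information only to let the codebook of $X_0$ depend on $m_{p0}$. The rates per symbol are

$$r_{p0}=(m\ell-k_1)\lambda,\quad r_{c0}=(m\ell-k_2)\lambda,\quad r_{c1}=k_2\lambda,\quad r_{p1}=I(S_1;Y_p\mid S_0,X_0).$$

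As usual, rates and powers are reduced by an arbitrarily small amount.

*Secondary receiver.* The four components reach it on orthogonal subspaces. It decodes $m_{p0}$, and then $m_{c0}$ and $m_{c1}$. The cognitive rate is $m\lambda=C_c$.

*Primary receiver.* It decodes $(m_{p0},m_{c0})$ treating $S_1$ and $X_1$ as noise, and then decodes $m_{p1}$. A wrong $m_{p0}$ changes both $S_0$ and $X_0$, so decoding succeeds if

$$r_{p0}+r_{c0}<I(S_0,X_0;Y_p),\qquad r_{c0}<I(X_0;Y_p\mid S_0). \tag{4}$$

Since $\Pi_1D\Pi_2=0$, the compression of $\Omega_p$ to $E_1\oplus E_2$ is block diagonal. Hence $S_1$ and $X_1$ do not interfere with each other, and

$$r_{p1}=k_1\lambda+\tfrac\epsilon2\operatorname{tr}(B_1\Pi_1)+O(\epsilon^2)\ell,$$

$$I(S_1,X_1;Y_p\mid S_0,X_0)=(k_1+k_2)\lambda-\tfrac\delta2\operatorname{tr}(B_2\Pi_2)+O(\delta^2)\ell .$$

Subtracting the last quantity from the Gaussian value of (3) gives

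$$I(S_0,X_0;Y_p)\ge r_{p0}+r_{c0}+\ell\left(\tfrac12d\delta\Delta-O(\delta^2)\right).$$

Also $I(S_0;Y_p)\le I(S_0;Y_p\mid S_1,X_c)\le r_{p0}+O(\epsilon)\ell$. So both conditions in (4) hold for small $\delta$. By (2), the primary rate is

$$\frac{r_{p0}+r_{p1}}{\ell}\ge C_p+\tfrac12d\epsilon\Delta-O(\epsilon^2)>C_p .$$

This proves part 1 of Theorem 3.1.

### 4.3 The converse part

#### 4.3.1 Proof outline

Suppose that $\mathsf M$ does not halt and that $(C_p-\kappa,C_c-\kappa)\in\mathcal C$, where $\kappa=\epsilon^4$. We first show that a cognitive code of nearly full rate can depend on $m_p$ only through what the secondary receiver overhears. We then attach to the code two random positive semidefinite matrices, built from estimation errors. The rates force these matrices to be large, and decodability forces them to be nearly orthogonal. Rounding them to projections contradicts Proposition 4.1(b).

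#### 4.3.2 Codes of nearly full cognitive rate

By Fano's inequality there is a code of some length $n$ with

$$H(m_p\mid Y_p^n)\le\kappa n,\qquad I(m_p;Y_p^n)\ge n(C_p-3\kappa),\qquad I(m_c;Y_s^n)\ge n(C_c-3\kappa).$$

Write $U=m_p$, $S=X_p^n$ and $Y_s^n=(Y',Y'')=(S+Z',X_c^n+Z'')$. We smooth the cognitive input by setting $X=X_c^n+\epsilon N$, where $N$ is an independent standard Gaussian vector. Let $Y$ be the primary output when the input is $(S,X)$.

**Lemma 4.2.**

$$I(U;X\mid Y')\le3\epsilon^2n, \tag{5}$$

$$H(U\mid Y)=O(\epsilon^2)n,\qquad I(U;Y)\ge n\left(C_p-O(\epsilon^2)\right), \tag{6}$$

$$I(X;X+Z''\mid U)\ge n(C_c-3\kappa). \tag{7}$$

*Proof.* The message $m_c$ is independent of $(U,Y')$. Therefore

$$I(m_c;Y_s^n)=h(Y''\mid Y')-h(Y''\mid Y',m_c)\le nC_c-I(X_c^n;Y''\mid Y',m_c),$$

and the last mutual information is at most $3\kappa n$. Now $X$ can be generated by averaging $\epsilon^{-2}$ conditionally independent copies of $Y''$. Mutual information is subadditive over such copies, so

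$$I(U;X\mid Y')\le I(U;m_c\mid Y')+I(X_c^n;X\mid Y',m_c)\le0+3\kappa\epsilon^{-2}n .$$

This is (5).

Next, $Y=Y_p^n+\epsilon H_{pc}N$. Hence $h(Y)\ge h(Y_p^n)$, and

$$h(Y\mid U)-h(Y_p^n\mid U)=I(N;Y\mid U)\le I(N;Y\mid U,m_c)=O(\epsilon^2)n .$$

Thus $I(U;Y)\ge I(U;Y_p^n)-O(\epsilon^2)n$, which gives (6).

Finally, the left side of (7) is at least $h(Y''\mid U)-h(Z'')=I(m_c;Y_s^n\mid U)\ge I(m_c;Y_s^n)$. ∎

#### 4.3.3 The two estimation errors

From now on $T=(S,X)$, and $Z_1,Z_2$ denote standard Gaussian vectors independent of $(U,X)$. Define

$$f_1(A)=I(S;A^{1/2}S+Z_1\mid X),\qquad f_2(A)=I(X;A^{1/2}X+Z_2\mid U),\qquad g(\Omega)=I(T;V_\Omega).$$

Given $X$, the first half of $V_\Omega$ is a sufficient statistic for $U$. Given $U$, the second half is sufficient for $X$. So, if $\Omega$ has diagonal blocks $\Omega_{11}$ and $\Omega_{22}$,

$$I(U;V_\Omega\mid X)=f_1(\Omega_{11}),\qquad I(X;V_\Omega\mid U)=f_2(\Omega_{22}).$$

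The chain rule then gives

$$\Phi(\Omega):=I(U;X\mid V_\Omega)=I(U;X)+f_1(\Omega_{11})+f_2(\Omega_{22})-g(\Omega). \tag{8}$$

For $t\in[0,1]$ let

$$A(t)=(I-t\delta B_2)\oplus(1+\delta\beta_2).$$

Then $A(0)\succeq I$, and $A(1)$ is the lower right block of $\Omega_p$. Keeping only the $dn$ coordinates of the main antennas, define

$$e_1=\mathbb E[S\mid X,\,S+Z_1]-S,\qquad e_2(t)=\mathbb E[X\mid U,\,A(t)^{1/2}X+Z_2]-X .$$

Let $J_1$ and $J_2(t)$ be the $dn\times dn$ main blocks of

$$\mathbb E\big[\operatorname{Cov}(S\mid X,\,S+Z_1)\,\big|\,U,X\big]\quad\text{and}\quad\mathbb E\big[\operatorname{Cov}(X\mid U,\,A(t)^{1/2}X+Z_2)\,\big|\,U,X\big]. \tag{9}$$

These are posterior covariances averaged over the noise, with the transmitted signals held fixed. They are positive semidefinite functions of $(U,X)$, and $\mathbb EJ_i=\mathbb E[e_ie_i^{\mathsf T}]\preceq2I$.

**Lemma 4.3.**

$$\mathbb E\,\tau(B_1J_1)\ge\rho_1-O(\epsilon),\qquad \int_0^1\mathbb E\,\tau(B_2J_2(t))\,dt\ge\rho_2-O(\delta).$$

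*Proof.* We have

$$I(U;Y)\le I(U;X)+f_1(I+\epsilon\bar B_1),\qquad I(U;X)+f_1(I)=I(U;Y')+I(U;X\mid Y').$$

Since $I(U;Y')\le nm\lambda$, it follows from (2), (5) and (6) that

$$f_1(I+\epsilon\bar B_1)-f_1(I)\ge n\left(\tfrac12d\epsilon\rho_1-O(\epsilon^2)\right).$$

Replacing $\bar B_1$ by $B_1\oplus0$ can only increase the left side. By Lemma D.2, it is then at most $\frac\epsilon2\operatorname{tr}(B_1\mathbb EJ_1)$. This proves the first claim.

For the second, $I(U;Y)=g(\Omega_p)-f_2(A(1))$, and (7) gives $f_2(A(0))\ge f_2(I)\ge n(C_c-3\kappa)$. Together with (2), (3) and (6), these yield

$$f_2(A(0))-f_2(A(1))\ge n\left(\tfrac12d\delta\rho_2-O(\delta^2)\right).$$

By Lemma D.2, the left side equals $\frac\delta2\int_0^1\operatorname{tr}(B_2\mathbb EJ_2(t))\,dt$. ∎

The next lemma is the heart of the converse.

**Lemma 4.4.**

$$\int_0^1\mathbb E\,\tau\big(J_1DJ_2(t)D\big)\,dt=O(\delta), \tag{10}$$

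$$\mathbb E[J_i^2]\preceq\mathbb EJ_i+O(\delta)I\qquad(i=1,2). \tag{11}$$

*Proof.* See Appendix A.

#### 4.3.4 From estimation errors to subspaces

Let $\eta=\delta^{1/4}$, and let $\Pi_i$ be the spectral projection of $J_i$ on $[\eta,\infty)$. Then

$$2J_i-J_i^2\preceq\Pi_i+2\eta I,\qquad \Pi_i\preceq J_i/\eta .$$

By (11) and the first of these inequalities,

$$\mathbb E\,\tau(B_iJ_i)\le\mathbb E\,\tau\big(B_i(2J_i-J_i^2)\big)+O(\delta)\le\mathbb E\,\tau(B_i\Pi_i)+O(\eta).$$

By the second,

$$\|\Pi_1D\Pi_2\|_2^2=\tau(\Pi_1D\Pi_2D)\le\eta^{-2}\tau(J_1DJ_2D).$$

Hence (10) and Jensen's inequality give $\int_0^1\mathbb E\|\Pi_1D\Pi_2\|_2\,dt=O(\eta)$.

Apply Proposition 4.1(b) with $\ell=n$ for each value of $(U,X,t)$, and average. With Lemma 4.3 we obtain

$$\rho_1+\rho_2-O(\delta)\le\rho_1+\rho_2-\Delta+O(\delta^{1/4}).$$

This is false for small $\delta$, and Theorem 3.1 is proved. ∎

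## 5 System-level Considerations

### 5.1 Where the difficulty lies

The scheme of Section 4.2 uses only Gaussian codebooks, linear precoding and rate splitting. What cannot be determined is the number $\ell$ of channel uses over which to precode. The least $\ell$ in Proposition 4.1(a) has no computable bound, since a search over each fixed $\ell$ is decidable.

More generally, any inner or outer bound that an algorithm can evaluate to arbitrary precision differs from $\mathcal C$ on some channel. This covers every region given by a finite optimization over Gaussian covariance matrices, including such regions for blocks of computable length.

### 5.2 High power and per-antenna constraints

The matrices in (1) and the gap $\kappa$ do not depend on $p$, and the proof holds for all $p\ge\epsilon^{-2}$. The difficulty therefore persists at arbitrarily high SNR. The converse uses only total power and the forward part uses white inputs, so the theorem also holds under per-antenna constraints.

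The gap per antenna is very small. The result is consistent with the constant-gap approximation of [7].

### 5.3 Extension to complex baseband

A complex channel with real gain matrices is two copies of the real channel. Theorem 3.1 and Corollary 3.2 therefore hold for complex channels as well.

### 5.4 What is not settled

The number of antennas in (1) grows with $\mathsf M$. We make no claim for a fixed number of antennas, and in particular none for the scalar channel with a high interference gain. Also, in the forward part the primary receiver decodes some of the cognitive message. The theorem does not apply if that receiver must ignore the cognitive codebook.

## Appendix A: Proof of Lemma 4.4

We compare two auxiliary receivers. They have the same diagonal SNR blocks and differ only in whether the two signals are mixed. For $j\in\{0,1\}$ let

$$\Omega_j(t)=\begin{bmatrix}I&j\delta\bar D\\ j\delta\bar D&A(t)\end{bmatrix}.$$

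**Step 1: $\Phi(\Omega_j(1))=O(\epsilon)n$.** For $j=0$ the observation consists of a copy of $Y'$ and a noisy observation $W$ of $X$ alone. Since

$$I(U;X\mid Y')=I(U;W\mid Y')+I(U;X\mid Y',W),$$

the claim follows from (5).

For $j=1$, (6) gives $\Phi(\Omega_p)\le H(U\mid Y)=O(\epsilon^2)n$. The matrices $\Omega_1(1)$ and $\Omega_p$ differ by $\epsilon\bar B_1$ in one block. By Lemma D.2, each term of (8) changes by $O(\epsilon)n$ between them.

**Step 2: knowing $U$ barely helps to estimate $X$.** Write $V=V_{\Omega_j(t)}$, and let $w_j(t)$ be the main part of $\mathbb E[X\mid U,V]-\mathbb E[X\mid V]$. The error covariances of these two estimates differ by $\mathbb E[w_jw_j^{\mathsf T}]$. Differentiating (8) with Lemma D.2 gives

$$\frac{d}{dt}\Phi(\Omega_j(t))=\frac\delta2\,\mathbb E[w_j^{\mathsf T}B_2w_j]\ge\frac\delta2\,\mathbb E|w_j|^2 .$$

Since $\Phi\ge0$, Step 1 yields

$$\int_0^1\mathbb E|w_j(t)|^2\,dt=O(\epsilon/\delta)\,n=O(\delta^4)\,n. \tag{12}$$

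**Step 3: the errors are nearly orthogonal at both receivers.** Fix $t$. Realize the noise in $V$ as $\Xi=(Z_1,A(t)^{1/2}Z_2)$, where

$$\mathbb E[Z_1Z_2^{\mathsf T}]=jR,\qquad R=\delta\bar DA(t)^{-1/2}.$$

Write $\mathbb E_j$ for expectation under this coupling.

By the sufficiency noted before (8), for either value of $j$ the vector $e_1$ is the main part of $\mathbb E[S\mid X,V]-S$, and $e_2$ is the main part of $\mathbb E[X\mid U,V]-X$. Thus $e_1$ is orthogonal to every square-integrable function of $(X,V)$. The vector $e_2-w_j$ is such a function. Hence

$$\big|\mathbb E_j\langle e_1,De_2\rangle\big|=\big|\mathbb E_j\langle e_1,Dw_j\rangle\big|\le O(\sqrt n)\,\big(\mathbb E|w_j|^2\big)^{1/2}. \tag{13}$$

**Step 4: comparing the two receivers.** Condition on $(U,X)$. Then $e_1$ is a function of $Z_1$ and $e_2$ is a function of $Z_2$. Neither function depends on $j$.

Let $\hat J_1$ and $\hat J_2$ be the $dn\times mn$ matrices formed by the main rows of the two matrices in (9). Differentiating Bayes' formula shows that the Jacobian of the posterior mean, with respect to an observation $A^{1/2}(\cdot)+Z$, is the posterior covariance times $A^{1/2}$. These Jacobians are bounded, because $S$ has finite support and $X$ is a finite Gaussian mixture with a common covariance. Gaussian integration by parts gives

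$$\mathbb E[e_1Z_1^{\mathsf T}\mid U,X]=\hat J_1,\qquad \mathbb E[e_2Z_2^{\mathsf T}\mid U,X]=\hat J_2A(t)^{1/2}. \tag{14}$$

Apply Lemma D.3 conditionally to $e_1$ and $De_2$. The product of their conditional means is the same for $j=0$ and $j=1$, and for $j=0$ it is the only term. For $j=1$ the linear term is

$$\operatorname{tr}\big(\hat J_1RA(t)^{1/2}\hat J_2^{\mathsf T}D\big)=\delta\operatorname{tr}\big(\hat J_1\bar D\hat J_2^{\mathsf T}D\big)=\delta\operatorname{tr}(J_1DJ_2D).$$

We have $\|R\|=O(\delta)$ and $\mathbb E|e_i|^2\le2dn$. Averaging over $(U,X)$ and bounding the remainder by Cauchy–Schwarz,

$$\mathbb E_1\langle e_1,De_2\rangle-\mathbb E_0\langle e_1,De_2\rangle=\delta\,\mathbb E\operatorname{tr}(J_1DJ_2D)+O(\delta^2)n .$$

By (12) and (13), the integral of the left side over $t$ is $O(\delta^2)n$. Dividing by $\delta dn$ proves (10).

**Step 5: second moments.** Bessel's inequality and (14) give

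$$\mathbb E[e_1e_1^{\mathsf T}\mid U,X]\succeq\hat J_1\hat J_1^{\mathsf T}\succeq J_1^2,$$

$$\mathbb E[e_2e_2^{\mathsf T}\mid U,X]\succeq\hat J_2A(t)\hat J_2^{\mathsf T}\succeq(1-\delta\|B_2\|)J_2^2 .$$

Take expectations and use $\mathbb E[e_ie_i^{\mathsf T}]=\mathbb EJ_i\preceq2I$. This proves (11). ∎

## Appendix B: Proof of Proposition 4.1

### B.1 Nonlocal games

A game has $q$ questions, $k$ answers, a rational distribution $\pi(x,y)$ on pairs of questions, and a rule that accepts or rejects each pair of answers. Let $\mathcal R$ be the set of ordered pairs $((x,a),(y,b))$ such that $\pi(x,y)>0$ and the answers $a,b$ are rejected.

We use MIP\* = RE [12] in its synchronous form. See [13, Section 3] for this form, and [14, Theorem 3.6] for the passage to matrix traces.

**Theorem B.1 ([12]).** *There is an algorithm that maps $\mathsf M$ to a game with the following properties. If $\mathsf M$ halts, there are projective measurements $\{P_{x,a}\}_a$ on finite-dimensional spaces for which*

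$$\sum_{\mathcal R}\pi(x,y)\,\tau(P_{x,a}P_{y,b})$$

*is arbitrarily small. If $\mathsf M$ does not halt, every finite-dimensional entangled strategy is rejected with probability at least $1/2$.*

Writing complex matrices as real matrices of twice the size preserves these traces, so we work over $\mathbb R$.

Number the pairs $(x,a)$ by $s=1,\dots,qk$. Join distinct $s$ and $t$ by an edge if they share a question, or if $(s,t)$ or $(t,s)$ lies in $\mathcal R$. Conflict graphs of this kind are also used in [15]. Set $\chi_s=0$ if $(s,s)\in\mathcal R$ and $\chi_s=1$ otherwise. For symmetric matrices $0\preceq M_s\preceq I$ of a common size, put

$$\varphi(M)=q-\sum_s\chi_s\tau(M_s)+4\sum_{\text{edges }\{s,t\}}\tau(M_sM_t).$$

**Lemma B.2.** *If $\mathsf M$ halts, then $\varphi$ takes arbitrarily small values on families of projective measurements. Otherwise $\varphi\ge\varphi_0:=1/(196k^4)$ everywhere.*

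*Proof.* For projective measurements, $\sum_s\tau(P_s)=q$. So $\varphi$ is a fixed combination of traces, each of which either vanishes or appears in the sum of Theorem B.1. This gives the first claim.

For the second, let $\Sigma_x=\sum_aM_{x,a}$ and

$$f=\sum_x\|I-\Sigma_x\|_2^2+\sum_{(s,t)\in\mathcal R}\tau(M_sM_t).$$

Expand the squares and use $\tau(M_s^2)\le\tau(M_s)$ and $\tau(M_sM_t)\ge0$. This shows that $f\le\varphi$.

Let $L_x=\max(\Sigma_x,I)^{-1/2}$. The matrices $L_xM_{x,a}L_x$ sum over $a$ to $\min(\Sigma_x,I)$. Adding $(I-\Sigma_x)_+$ to one of them gives a measurement $\{M'_{x,a}\}_a$. Since $\|I-L_x\|_2\le\|I-\Sigma_x\|_2$, we have $\|M'_{x,a}-M_{x,a}\|_2\le3\sqrt f$.

Two players who use these measurements on a maximally entangled state are rejected with probability

$$\sum_{\mathcal R}\pi(x,y)\,\tau(M'_{x,a}M'_{y,b})\le f+6k^2\sqrt f .$$

This is at least $1/2$, so $f\ge\varphi_0$. ∎

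### B.2 A single projection

Let $d=2qk$, and index the coordinates of $\mathbb R^d$ by $s=\pm1,\dots,\pm qk$. Let $\Lambda=\operatorname{diag}(s)$. On the positive indices, let $G$ be the adjacency matrix of the graph and let $B_0=\operatorname{diag}(\chi_s-2\deg s)$. Extend both by zero. Choose an integer $L$ with $16d^4/L^2\le\varphi_0/(2d)$. For a projection $\Pi$ on $\mathbb R^d\otimes\mathbb R^\ell$, put

$$F(\Pi)=\tau(B_0\Pi)+\|[G,\Pi]\|_2^2-L^2\|[\Lambda,\Pi]\|_2^2 .$$

Let $M=\operatorname{diag}(M_s)$ be the block-diagonal part of $\Pi$. Its blocks satisfy $0\preceq M_s\preceq I$, and

$$\tau(B_0\Pi)+\|[G,M]\|_2^2=\frac1d\Big(\sum_{s>0}(\chi_s-2\deg s)\,\tau(M_s)+2\sum_{\text{edges}}\|M_s-M_t\|_2^2\Big)\le\frac{q-\varphi(M)}d .$$

Equality holds when the blocks are projections. In particular,

$$F(\Pi)=\frac{q-\varphi(M)}{d}\qquad\text{if $\Pi$ is block diagonal.} \tag{15}$$

In general, let $z=\|\Pi-M\|_2$. The diagonal entries of $\Lambda$ are distinct integers, so $z\le\|[\Lambda,\Pi]\|_2$. Since $\|G\|\le d$, we have $\|[G,\Pi]\|_2^2\le\|[G,M]\|_2^2+8d^2z$. Finally, $8d^2z-L^2z^2\le16d^4/L^2$. Hence, if $\mathsf M$ does not halt,

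$$F(\Pi)\le\frac{q-\varphi_0/2}{d}\qquad\text{for every }\Pi. \tag{16}$$

### B.3 A pair of projections

Let $W=L\Lambda+G$. Choose a positive integer $c$ such that $B_2:=cI+L\Lambda-G\succeq2I$. For a small rational $\theta\in(0,1)$, set

$$D=I+\theta W,\qquad B_1=B_2-\theta B_0 .$$

We require $D\succeq I/2$ and $B_1\succeq I$.

Given $\Pi$, write $\Pi^\perp=I-\Pi$. The projection onto the range of $D\Pi$ is

$$\tilde\Pi=D\Pi\,(\Pi D^2\Pi+\Pi^\perp)^{-1}\,\Pi D=\Pi+\theta\,(\Pi^\perp W\Pi+\Pi W\Pi^\perp)+O(\theta^2). \tag{17}$$

The error comes from a Neumann series. It is bounded in operator norm, with a computable constant that does not depend on $\ell$ or $\Pi$. Moreover,

$$\tau\big(B_2(\Pi^\perp W\Pi+\Pi W\Pi^\perp)\big)=\tau\big([W,\Pi]^{\mathsf T}[B_2,\Pi]\big)=L^2\|[\Lambda,\Pi]\|_2^2-\|[G,\Pi]\|_2^2 .$$

Therefore

$$\tau(B_1\tilde\Pi^\perp)+\tau(B_2\Pi)=\tau(B_1)+\theta F(\Pi)+O(\theta^2). \tag{18}$$

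Put $\Delta=\theta\varphi_0/(16d)$, and choose $\theta$ so small that the error in (18) is at most $\Delta$ in absolute value. Define

$$\sigma=\tau(B_1)+\frac{\theta q}{d},\qquad \rho_2=\frac ck-\Delta,\qquad \rho_1=\sigma-\frac ck-3\Delta .$$

Since $\tau(B_2)=c$ and $q/d=1/(2k)$, we have $\rho_i<\tau(B_i)$ for $i=1,2$.

*Proof of (a).* Take projective measurements $\{P_s\}$ with $\theta\varphi/d\le\Delta$. Let $\Pi_2$ be block diagonal, with $P_s$ in both position $s$ and position $-s$. Then $\tau(\Lambda\Pi_2)=\tau(G\Pi_2)=0$ and $\tau(\Pi_2)=1/k$. So

$$\tau(B_2\Pi_2)=c/k=\rho_2+\Delta .$$

Let $\Pi_1=\tilde\Pi_2^\perp$. Then $\Pi_1D\Pi_2=0$. By (15) and (18),

$$\tau(B_1\Pi_1)\ge\sigma-2\Delta-c/k=\rho_1+\Delta .$$

*Proof of (b).* By (16) and (18),

$$\tau(B_1\tilde\Pi_2^\perp)+\tau(B_2\Pi_2)\le\sigma-7\Delta\le\rho_1+\rho_2-\Delta .$$

The first expression in (17) shows that $\|\Pi_1\tilde\Pi_2\|_2\le4\|D\|\,\|\Pi_1D\Pi_2\|_2$. Also $\tilde\Pi_2^\perp\Pi_1\tilde\Pi_2^\perp\preceq\tilde\Pi_2^\perp$, and the left side differs from $\Pi_1$ by at most $2\|\Pi_1\tilde\Pi_2\|_2$ in the norm $\|\cdot\|_2$. Hence

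$$\tau(B_1\Pi_1)\le\tau(B_1\tilde\Pi_2^\perp)+8\|B_1\|\,\|D\|\,\|\Pi_1D\Pi_2\|_2 .$$

Any rational $c_0\ge8\|B_1\|\,\|D\|$ completes the proof. ∎

## Appendix C: Proof of Proposition 3.3

For achievability, send $m_p$ from both transmitters with joint covariance $Q-(0\oplus K)$. Add a dirty-paper codeword [11] of covariance $K$ that carries $m_c$, as in [1], [6].

For the converse, we use the extremal inequality of Liu and Viswanath [9], in the block form that follows from [10]. Write $\psi_H(K)=\frac12\log\det(I+HKH^{\mathsf T})$. If $\mu\ge1$ and $\frac1n\sum_i\mathbb E[\hat X_i\hat X_i^{\mathsf T}]\preceq K_0$, then for any $U$ such that $(U,\hat X^n)$ is independent of the noise,

$$I(\hat X^n;H\hat X^n+Z^n\mid U)-\mu I(\hat X^n;H'\hat X^n+Z^n\mid U)\le n\max_{0\preceq K\preceq K_0}\big[\psi_H(K)-\mu\psi_{H'}(K)\big]. \tag{19}$$

Given a code, let $Q$ be the time-averaged second-moment matrix of $T$. Let $\hat X$ be the residual of the linear regression of $X_c$ on $X_p$ under $Q$, and let $K_0$ be its second-moment matrix. Then $0\oplus K_0\preceq Q$. By Fano's inequality, up to $o(n)$ terms,

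$$nR_c\le I(\hat X^n;Y_s^n\mid m_p),\qquad nR_p\le n\psi_{H_p}(Q)-I(\hat X^n;Y_p^n\mid m_p).$$

Now (19) proves the claim for $\mu\ge1$.

If $H_{pc}^{\mathsf T}H_{pc}\preceq H_{sc}^{\mathsf T}H_{sc}$, then $\psi_{H_{sc}}-\psi_{H_{pc}}$ is nondecreasing in $K$. So $K=K_0$ attains the maximum in (19) at $\mu=1$. It also gives the Gaussian upper bound on $R_c$. Convex combinations of these two bounds cover $0\le\mu<1$, so $\mathcal C$ and $\mathcal G$ have the same supporting lines. ∎

## Appendix D: Supporting results

**Lemma D.1.** *Let $I/2\preceq\Omega\preceq2I$ be $N\times N$, and let $T$ have average power at most $p+1$ per coordinate. Then*

$$I(T;V_\Omega)\le\tfrac N2\log(p+3)+\tfrac12\log\det\Omega .$$

*The white Gaussian input of power $p$ attains at least $\frac N2\log p+\frac12\log\det\Omega$.*

*Proof.* The vector $\Omega^{-1}V_\Omega$ equals $T$ plus noise of covariance $\Omega^{-1}\preceq2I$. Bound its entropy by that of a white Gaussian of the same power. For the second claim, use $\det(I+p\Omega)\ge\det(p\Omega)$. ∎

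**Lemma D.2.** *Let $T$ have finite second moments, and let $(T,W)$ be independent of the noise. On $\Omega\succ0$, the gradient of $I(T;V_\Omega\mid W)$ is $\frac12M(\Omega)$, where $M(\Omega)=\mathbb E\operatorname{Cov}(T\mid V_\Omega,W)$. The matrix $M(\Omega)$ is nonincreasing in $\Omega$, and $M(\Omega)\preceq\Omega^{-1}$.*

*Proof.* The gradient formula is that of Palomar and Verdú [20], averaged over $W$. Increasing $\Omega$ amounts to adding a further observation with independent noise, which gives monotonicity. The estimator $\Omega^{-1}V_\Omega$ gives the bound. ∎

The last lemma is the classical Hermite expansion for correlated Gaussians. Hermite polynomials were used to study Gaussian networks in [22].

**Lemma D.3.** *Let $Z_1,Z_2$ be jointly Gaussian standard vectors with $\mathbb E[Z_1Z_2^{\mathsf T}]=R$. Let $a=a(Z_1)$ and $b=b(Z_2)$ be square-integrable vectors of equal dimension, and put $K_a=\mathbb E[aZ_1^{\mathsf T}]$ and $K_b=\mathbb E[bZ_2^{\mathsf T}]$. Then*

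$$\big|\mathbb E\langle a,b\rangle-\langle\mathbb Ea,\mathbb Eb\rangle-\operatorname{tr}(K_aRK_b^{\mathsf T})\big|\le\|R\|^2\big(\mathbb E|a|^2\,\mathbb E|b|^2\big)^{1/2}.$$

*Proof.* Rotate $Z_1$ and $Z_2$ so that $R$ is diagonal, with entries $r_i$. The orthonormal Hermite polynomials satisfy

$$\mathbb E[h_\alpha(Z_1)h_\beta(Z_2)]=\mathbf 1_{\alpha=\beta}\prod_ir_i^{\alpha_i}.$$

The two subtracted terms are the contributions of degrees zero and one. Every other product is at most $\|R\|^2$ in absolute value, and Cauchy–Schwarz finishes the proof. ∎
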